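\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{M_{\rm c}}
\newcommand{\Mr}{M_{\rm c}^{\rm rad}}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title{On the mass concentrated by collapsing boson stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantization problem for finite-time blowup of the $L^2$-critical boson star equation
$$i\partial_t u=\sqrt{-\Delta+m^2}\,u-(|x|^{-1}*|u|^2)u$$
in $\R^3$, and we show that the blowup mass has no quantum. For every sufficiently large $M$ there is a smooth solution of mass $M$ that blows up at a single point and concentrates there all of its mass except at most $7/\log M$. The gaps between possible blowup masses therefore tend to zero, which excludes quantization in multiples of the critical mass or in any other uniformly discrete set.

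For the Hartree equation, which includes fermionic stars, we prove that quantization fails altogether: the masses concentrated by radial solutions are dense in the half-line above the radial critical mass.

The proofs are non-perturbative. They use neither uniqueness nor nondegeneracy of ground states.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is about the amount of mass that falls into the singularity when a solution of the boson star equation
\begin{equation}\label{eq:pde}
i\partial_t u=\sqrt{-\Delta+m^2}\,u-(|x|^{-1}*|u|^2)u,\qquad u(0,\cdot)=u_0,
\end{equation}
blows up. Here $x\in\R^3$ and $m\geq0$. The equation is the mean-field model for a star made of gravitating relativistic bosons \cite{LiYa,ElSc}. We write $p=-i\nabla$, $\omega=\sqrt{p^2+m^2}$ and
$$M[u]=\int|u|^2,\qquad K[u]=\langle u,|p|u\rangle,\qquad D[u]=\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|}\,dx\,dy .$$
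The energy is $E[u]=\frac12\langle u,\omega u\rangle-\frac14D[u]$.

By \cite{Le}, each $u_0\in H^s$ with $s\geq1/2$ generates a unique maximal solution $u\in C^0([0,T);H^s)$, along which $M$ and $E$ are conserved. If $T<\infty$, then $K[u(t)]\to\infty$ as $t\to T^-$. This cannot happen below the critical mass
$$\Mc=\inf_{u\neq0}\frac{2K[u]M[u]}{D[u]} .$$
Fr\"ohlich and Lenzmann \cite{FrLe} proved that smooth, compactly supported radial data of negative energy do blow up.

Lenzmann and Lewin \cite[Theorem 1]{LeLe} showed that every solution with $T<\infty$ has a final state. As $t\to T^-$, the function $u(t)$ converges weakly in $L^2$ to some $u_*$, and $|u(t)|^2$ converges weakly to a measure $\mu$. This measure has total mass $M[u_0]$ and an atom of mass at least $\Mc$. They asked whether the mass of the atom is quantized, that is, restricted to a discrete set of values.

Several related results suggest a positive answer. For the $L^2$-critical NLS near the ground state mass, Merle and Rapha\"el \cite{MeRa} proved that exactly the ground state mass is concentrated. The multi-bubble solutions of the half-wave equation in \cite{CSZ} concentrate one ground state mass at each blowup point. In contrast, the relativistic Vlasov--Poisson system has a continuous family of self-similar collapses \cite{LMR}. Recent work has settled the uniqueness and nondegeneracy of the ground state of \eqref{eq:pde} \cite{CGWY}, the NLS counterpart of the blowup conjecture of \cite{LeLe} (see \cite{Zh}), and questions on blowup for the one-dimensional half-wave equation \cite{Pa,KKP}. We are not aware of an earlier solution of \eqref{eq:pde} for which $\mu$ is known to have an atom larger than $\Mc$.

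\subsection{Blowup masses of the boson star equation}
Let $\mathfrak M$ be the set of all numbers that occur as the mass of an atom of a blowup measure $\mu$ of \eqref{eq:pde}. Our first result says that the gaps of $\mathfrak M$ close at infinity.

\begin{thm}[\bf No Quantum of Mass]\label{thm:gap}
There is a universal constant $M_0$ with the following property. For every $m\geq0$ and every $M\geq M_0$, there exists $u_0\in C_0^\infty(\R^3)$ with $M[u_0]=M$ whose solution blows up in finite time, with
$$\mu=M_*\,\delta_{x=0}+|u_*|^2\qquad\text{and}\qquad M-\frac{7}{\log M}\leq M_*\leq M .$$
In particular, $\operatorname{dist}(M,\mathfrak M)\to0$ as $M\to\infty$.
\end{thm}

These solutions are vortices. Let $R_\theta$ be the rotation by the angle $\theta$ about the $x_3$-axis. For an integer $\ell\geq1$ we set
$$X_\ell=\big\{u\in H^{1/2}(\R^3):\ u(R_\theta x)=e^{i\ell\theta}u(x)\text{ for all }\theta\big\},\qquad
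M_\ell=\inf_{u\in X_\ell\setminus\{0\}}\frac{2K[u]M[u]}{D[u]},$$
and we let $X_\ell^+$ be the subspace of functions that are even in $x_3$. By uniqueness, the flow preserves both spaces. Data in $X_\ell$ with $M[u_0]<M_\ell$ give global solutions. The next theorem describes what happens just above this threshold.

\begin{thm}[\bf Vortex Case]\label{thm:vortex}
There is a universal constant $\alpha>0$ such that the following holds for all $m\geq0$ and $\ell\geq1$. Suppose that $u_0\in X_\ell^+$ satisfies $u_0,\,xu_0\in H^1$ and
\begin{equation}\label{eq:data}
M[u_0]\leq M_\ell+\alpha,\qquad E[u_0]<-m\,M[u_0].
\end{equation}
\begin{enumerate}
\item[$(i)$] {\bf Blowup:} The solution blows up at a finite time $T$.
\item[$(ii)$] {\bf Single blowup point:} For every $R>0$, we have $u(t)\to u_*$ strongly in $L^2(\{|x|\geq R\})$ as $t\to T^-$. Hence $\mu=M_*\delta_{x=0}+|u_*|^2$.
\item[$(iii)$] {\bf Concentrated mass:} $M_\ell\leq M_*\leq M[u_0]$.
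\end{enumerate}
For every $M\in(M_\ell,M_\ell+\alpha]$, there are such data in $C_0^\infty(\R^3)$ with $M[u_0]=M$.
\end{thm}

Some comments are in order.

\subsubsection*{Consequences for Quantization}
By Theorem \ref{thm:gap}, the set $\mathfrak M$ is contained neither in $\Mc\mathbb N$ nor in any set whose points are a fixed distance apart. It has at least $cM\log M$ elements below $M$, for large $M$. By Theorem \ref{thm:vortex}, each $M_\ell$ either belongs to $\mathfrak M$ or is an accumulation point of it.

\subsubsection*{Origin of the Logarithm}
Vorticity is known to raise the collapse threshold for NLS; see Fibich and Gavish \cite{FiGa} and Simpson and Zwiers \cite{SiZw}. The effect used here is specific to Newton's potential. A thin ring of radius $1$ and vorticity $\ell$ has kinetic energy about $\ell$ per unit mass, whereas its self-attraction grows like the logarithm of its inverse thickness. As a result, $M_\ell$ grows more slowly than $\ell$, and $M_{\ell+1}-M_\ell\to0$.

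\subsubsection*{What Remains Open}
We do not solve the quantization problem for \eqref{eq:pde} completely. We do not know whether $\mathfrak M$ has a finite accumulation point. Our solutions of \eqref{eq:pde} are not radial, and we neither prove nor disprove the expectation in \cite{LeLe} that radial solutions of mass close to $\Mc$ concentrate exactly $\Mc$. For the Hartree equation, the analogues of both questions are decided by Theorem \ref{thm:hartree} below.

\medskip
The main step in the proofs is to show that the lifespan is finite. The argument of \cite{FrLe} uses the second moment $\sum_j\langle x_ju,\omega x_ju\rangle$ and the bound $|x|^2|\nabla V|\lesssim1$ for the gravitational potential $V$, which follows from Newton's theorem. That bound is not available for vortices. We modify the second moment in two ways. First we add a second moment of the potential energy, which cancels the most singular error. Then we subtract a small multiple of a Morawetz functional with vector field $|x|x$, whose derivative absorbs the remaining errors.

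The resulting criterion, Proposition \ref{prop:crit}, applies whenever little mass can gather in a ball that is small compared with its distance to the origin. Its nonlocal commutators are computed by an extension to the half-space as in \cite{CaSi}, in the spirit of the resolvent formula of \cite{BHL}. The lower bound on $M_*$ comes from the concentration-compactness argument of \cite{HmKe,LeLe}, carried out inside $X_\ell$.

\subsection{Hartree theory}
In Hartree theory the state of a star is a trace-class operator $\gamma\geq0$ on $L^2(\R^3)$, with density $\rho_\gamma$. It evolves by
\begin{equation}\label{eq:hartree}
i\partial_t\gamma=\big[\,\omega-|x|^{-1}*\rho_\gamma\,,\,\gamma\,\big].
\end{equation}
Rank one operators correspond to \eqref{eq:pde}, and fermions obey the constraint $\gamma\leq1$. We consider operators of finite rank, $\gamma=\sum_{j=1}^n|u_j\rangle\langle u_j|$. Then \eqref{eq:hartree} is equation \eqref{eq:pde} for the $\C^n$-valued function $u=(u_1,\dots,u_n)$. The Cauchy theory recalled above remains valid \cite{FrLe2}, the norm $\|\gamma(t)\|$ is conserved, and the blowup measure $\mu=\lim_{t\to T^-}\rho_{\gamma(t)}$ exists \cite[Theorem 3]{LeLe}.

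We call $\gamma$ radial if it commutes with all rotations. Put $K[\gamma]=\tr(|p|\gamma)$, and define $D[\gamma]$ as above with $\rho_\gamma$ in place of $|u|^2$. For $\kappa>0$, the radial critical mass is
$$\Mr(\kappa)=\inf\big\{\tr\gamma:\ \gamma\neq0\text{ radial},\ 0\leq\gamma\leq\kappa,\ 2K[\gamma]\leq D[\gamma]<\infty\big\}.$$
It equals $\Mc$ when $\kappa\geq\Mc$, because $K[\gamma]\geq K[\sqrt{\rho_\gamma}]$ and $\Mc$ is attained by a radial function.

\begin{thm}[\bf Hartree Case]\label{thm:hartree}
Let $m\geq0$ and $\kappa>0$. Let $\mathfrak M_\kappa$ be the set of values of $\mu(\{0\})$ for the radial finite-rank solutions of \eqref{eq:hartree} with $0\leq\gamma_0\leq\kappa$ that blow up in finite time. Then
$$\overline{\mathfrak M_\kappa}=\big[\Mr(\kappa),\infty\big).$$
More precisely, for all $M\geq\Mr(\kappa)$ and $\eta>0$ there is such a solution with
$$M\leq\mu(\{0\})\leq\tr\gamma_0\leq M+\eta .$$
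\end{thm}

Thus the blowup mass is not quantized in Hartree theory, for bosons or for fermions. Taking $\kappa=\Mc$ shows that this is already so for radial data of mass arbitrarily close to $\Mc$. Any proof of quantization for \eqref{eq:pde} must therefore use the fact that the state has rank one.

\medskip
Section \ref{sec:crit} contains the blowup criterion. Theorems \ref{thm:gap} and \ref{thm:vortex} are proved in Section \ref{sec:vortex}, and Theorem \ref{thm:hartree} in Section \ref{sec:hartree}. The appendices contain the estimates on $M_\ell$ and two localized Hardy inequalities.

\medskip
\noindent\textbf{Conventions.}
We write $\|\cdot\|$ for the norm of $L^2(\R^3)$. Inner products are antilinear in the first argument. The letter $C$ denotes universal constants. Constants denoted by $C_0$ may depend on $u_0$, on $m$ and on the number $\delta$ below, but not on $t$. We use the inequalities of Hardy and Kato, $|x|^{-2}\leq4p^2$ and $|x|^{-1}\leq\frac\pi2|p|$, and Calder\'on's estimate \cite{Ca}, \cite[Appendix B]{LeLe}
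\begin{equation}\label{eq:calderon}
\big\|[\omega,\Psi]\big\|_{L^2\to L^2}\leq C\|\nabla\Psi\|_{L^\infty}.
\end{equation}

\section{A Criterion for Blowup}\label{sec:crit}

In this section $u$ may take values in $\C^n$. No symmetry is assumed.

\begin{prop}\label{prop:crit}
There is a universal constant $\eps_0>0$ with the following property. Let $u$ be a maximal solution of \eqref{eq:pde} on $[0,T)$, with $u_0,\,xu_0\in H^1$ and $E[u_0]<-mM[u_0]$. Suppose that, for some $0<\delta\leq1/6$,
\begin{equation}\label{eq:small}
\int_{B(x,3\delta|x|)}|u(t,y)|^2\,dy\leq\eps_0\qquad\text{for all }x\neq0\text{ and }t\in[0,T).
\end{equation}
Then $T<\infty$ and $\sup_{t<T}\|xu(t)\|_{H^{1/2}}<\infty$.
\end{prop}

The value of $\eps_0$ is fixed in the last step of the proof. We write $M=M[u_0]$, $\rho=|u|^2$, $V=|x|^{-1}*\rho$ and $v=p/\omega$.

\subsection*{Step 1 (Preliminaries)}
Since $u\in C^0([0,T);H^1)$, Hardy's inequality gives $V\in C^0([0,T);W^{1,\infty})$. From $[x_j,\omega]=iv_j$ we get
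\begin{equation}\label{eq:xu}
\partial_t(x_ju)=-i(\omega-V)(x_ju)+v_ju .
\end{equation}
This linear equation, together with the usual truncation of the weight, shows that $xu\in C^0([0,T);H^1)\cap C^1([0,T);L^2)$ and
\begin{equation}\label{eq:speed}
\|xu(t)\|\leq\|xu_0\|+t\sqrt M .
\end{equation}
This regularity justifies the time derivatives taken below. In particular $A=\Re\langle u,x\cdot p\,u\rangle$ satisfies the virial identity
\begin{equation}\label{eq:A}
\dot A=\langle u,p^2\omega^{-1}u\rangle-\tfrac12D[u]\leq2E[u_0].
\end{equation}

At each fixed time, let $U(x,z)=(e^{-z\omega}u)(x)$ for $z>0$. Integrals $\iint$ that involve $U$ are taken over $\R^3\times(0,\infty)$, and $\nabla$ acts on $x$. We have
$$x_jU=e^{-z\omega}(x_ju-izv_ju).$$
By dominated convergence in Fourier space, it follows that
\begin{equation}\label{eq:decay}
\|U\|+\big\||x|\nabla U\big\|+\big\||x|\,\omega U\big\|\to0\qquad\text{as }z\to\infty .
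\end{equation}
Kato's inequality gives
\begin{equation}\label{eq:kato}
\iint\frac{|e^{-z\omega}f|^2}{|x|}\leq\frac\pi2\int_0^\infty\langle f,|p|e^{-2z\omega}f\rangle\,dz\leq\frac\pi4\|f\|^2 .
\end{equation}
Finally, by \eqref{eq:speed},
\begin{equation}\label{eq:mass}
m^2\iint|x||U|^2\leq m^2\int_0^\infty e^{-2mz}\|u\|\big(\|xu\|+z\|u\|\big)\,dz\leq mMt+C_0 .
\end{equation}
The quantity that will control all errors is
$$L=\iint|x|\,|\nabla U|^2 .$$

\subsection*{Step 2 (Morawetz Inequality)}
Let $a(x)=|x|x$ and
$$B=\tfrac12(a\cdot p+p\cdot a)=|x|(x\cdot p-2i).$$
We claim that
\begin{equation}\label{eq:morawetz}
\frac{d}{dt}\langle u,Bu\rangle\geq2L-\pi M-\int|x|V\rho .
\end{equation}
The left side equals $2\Im\langle Bu,\omega u\rangle+\int\rho\,a\cdot\nabla V$. Since $|a(x)-a(y)|\leq(|x|+|y|)|x-y|$, we have
$$\int\rho\,a\cdot\nabla V=-\frac12\iint\frac{(a(x)-a(y))\cdot(x-y)}{|x-y|^3}\rho(x)\rho(y)\,dx\,dy\geq-\int|x|V\rho .$$

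For the kinetic term, put $\beta(z)=2\Im\langle BU,\omega U\rangle$. It tends to $0$ as $z\to\infty$, by \eqref{eq:decay}. We use $\partial_zU=-\omega U$, the symmetry of $B$, and the classical Morawetz identity for $-\Delta$. They give
$$-\beta'(z)=2\Im\langle BU,-\Delta U\rangle=\int\Big(2\,\overline{\nabla U}\cdot(\nabla a)\nabla U-\tfrac12\Delta(\operatorname{div}a)\,|U|^2\Big)dx .$$
Here $\nabla a\geq|x|$ as a matrix, and $\Delta(\operatorname{div}a)=8/|x|$. Integrating in $z$ and using \eqref{eq:kato}, we find $\beta(0)\geq2L-\pi M$. This proves \eqref{eq:morawetz}, and it also shows that $L$ is finite.

\subsection*{Step 3 (Weighted Potential Energy)}
We isolate the short-range part of the potential,
\begin{equation}\label{eq:V1}
V_1(x)=\int_{|x-y|\leq\delta|x|}\frac{\rho(y)}{|x-y|}\,dy,\qquad\text{so that}\qquad|x|V\leq|x|V_1+\frac M\delta .
\end{equation}
By \eqref{eq:small} and Lemma \ref{lem:hardy} in Appendix \ref{app:hardy},
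\begin{align}
\int V_1|f|^2&\leq C\eps_0\Big(K[f]+\delta^{-1}\int\frac{|f|^2}{|x|}\Big),\label{eq:H1}\\
\int V_1^2|f|^2&\leq C\eps_0^2\Big(\|\nabla f\|^2+\delta^{-2}\int\frac{|f|^2}{|x|^2}\Big).\label{eq:H2}
\end{align}
We deduce that
\begin{equation}\label{eq:pot}
\int|x|V\big(|u|^2+|vu|^2\big)\leq C\eps_0(L+mMt)+C_0 .
\end{equation}

To see this, let $f=u$ or $f=v_ju$, and put $F=e^{-z\omega}f$. The trace inequality in the half-space and \eqref{eq:kato} give
$$K\big[|x|^{1/2}f\big]\leq\iint\big|\nabla_{x,z}(|x|^{1/2}F)\big|^2\leq2\iint|x|\,|\nabla_{x,z}F|^2+CM .$$
The operators $v_j$ and $m/\omega$ have norm at most $1$ on $L^2$. Off the diagonal their kernels are bounded by $C|x-y|^{-3}$, uniformly in $m\geq0$. By Stein's theorem \cite{St}, such operators are bounded on $L^2(|x|^b\,dx)$ for $|b|<3$, and we use this with $b=1$. The derivatives of $F$ are $\nabla U$ and
$$\partial_zU=-v\cdot pU-\frac m\omega\,(mU),\qquad\nabla(v_jU)=v_j\nabla U,\qquad\partial_z(v_jU)=-p_jU .$$
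Together with \eqref{eq:mass}, this yields $K[|x|^{1/2}f]\leq C(L+mMt)+C_0$. Now \eqref{eq:pot} follows from \eqref{eq:V1} and from \eqref{eq:H1} applied to $|x|^{1/2}f$.

\subsection*{Step 4 (Second Moment of the Energy)}
Define
$$I=\sum_{j=1}^3\langle x_ju,\omega x_ju\rangle-\frac12\iint\frac{x\cdot y}{|x-y|}\rho(x)\rho(y)\,dx\,dy .$$
We claim that
\begin{equation}\label{eq:I}
\dot I\leq2A+C\eps_0(L+mMt)+C_0 .
\end{equation}
We have $\dot\rho=2\Im(\bar u\,\omega u)$ and $\omega x_ju=x_j\omega u-iv_ju$. Hence \eqref{eq:xu} gives
\begin{align*}
\frac d{dt}\sum_j\langle x_ju,\omega x_ju\rangle&=2A+2\sum_j\int V\Im\big(\overline{x_ju}\;\omega x_ju\big)\\
&=2A+\int|x|^2V\dot\rho-2\Re\int V\,\bar u\;x\cdot vu .
\end{align*}
Subtracting the derivative of the double integral, we obtain
\begin{equation}\label{eq:Idot}
\dot I=2A-2\Re\int V\,\bar u\;x\cdot vu+\int\Psi\dot\rho,
\end{equation}
where
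$$\Psi(x)=\int\psi(x,y)\rho(y)\,dy,\qquad\psi(x,y)=\frac{x\cdot(x-y)}{|x-y|}.$$
Unlike $|x|^2/|x-y|$, the kernel $\psi$ stays bounded as $y\to x$. This is the cancellation announced in the introduction. The second term in \eqref{eq:Idot} is controlled by \eqref{eq:pot}.

For the last term, note that $|\psi|\leq|x|$ and $|\nabla_x\psi|\leq1+|x|/|x-y|$. Choose a smooth function $0\leq\chi\leq1$ that equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. Let $\Psi_1$ be defined like $\Psi$, with $\psi$ multiplied by $\chi(|x-y|/(\delta|x|))$, and let $\Psi_0=\Psi-\Psi_1$. Then
$$|\nabla\Psi_0|\leq CM/\delta,\qquad|\Psi_1|\leq M|x|,\qquad|\nabla\Psi_1|\leq C|x|V_1 .$$
By \eqref{eq:calderon}, we have $|\int\Psi_0\dot\rho|=|\langle u,[\omega,\Psi_0]u\rangle|\leq C_0$.

To treat $\Psi_1$, we differentiate $2\int\Psi_1\Im(\bar U\omega U)\,dx$ in $z$ and integrate by parts in $x$. In view of \eqref{eq:decay}, this gives
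$$\int\Psi_1\dot\rho=2\iint\nabla\Psi_1\cdot\Im(\bar U\nabla U).$$
We use the Cauchy--Schwarz inequality, then \eqref{eq:H2} with $f=|x|^{1/2}U$ at each height $z$, and then \eqref{eq:kato}:
$$\Big|\int\Psi_1\dot\rho\Big|\leq CL^{1/2}\Big(\iint V_1^2\,|x||U|^2\Big)^{1/2}\leq C\eps_0L^{1/2}\big(L+\delta^{-2}M\big)^{1/2}\leq C\eps_0L+C_0 .$$
This proves \eqref{eq:I}.

\subsection*{Step 5 (Conclusion)}
Let $Y=I-\theta\langle u,Bu\rangle$ with $0<\theta\leq1$, and write $K[xu]=\sum_jK[x_ju]$. We first bound $Y$ from below.

Multiplication by $x_j/|x|$ is bounded on $L^2$ and, by Hardy's inequality, on $\dot H^1$. By interpolation it is bounded on $\dot H^{1/2}$. Therefore
$$|\langle u,Bu\rangle|=\Big|\Re\sum_j\big\langle|x|u,\,p_j(x_ju)\big\rangle\Big|\leq CK[xu].$$
Next, by \eqref{eq:V1}, \eqref{eq:H1} and \eqref{eq:speed},
$$\Big|\iint\frac{x\cdot y}{|x-y|}\rho(x)\rho(y)\,dx\,dy\Big|\leq\int|x|^2V\rho\leq C\eps_0K[xu]+C_0(1+t).$$
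We fix a small universal $\theta$. If $\eps_0$ is small enough, then
\begin{equation}\label{eq:lower}
Y\geq\tfrac12K[xu]-C_0(1+t).
\end{equation}

On the other hand, \eqref{eq:morawetz}, \eqref{eq:pot} and \eqref{eq:I} give
$$\dot Y\leq2A-2\theta L+C\eps_0(L+mMt)+C_0 .$$
We decrease $\eps_0$ so that $C\eps_0\leq\min(2\theta,1)$ in this inequality. By \eqref{eq:A}, we then have $\dot Y\leq(4E[u_0]+mM)t+C_0$. Combining this with \eqref{eq:lower}, we arrive at
$$K[xu(t)]\leq(4E[u_0]+mM)\,t^2+C_0(1+t)\qquad\text{for }t\in[0,T).$$
The coefficient of $t^2$ is negative, so $T<\infty$. The same inequality and \eqref{eq:speed} bound $xu(t)$ in $H^{1/2}$. Proposition \ref{prop:crit} is proved. \hfill$\blacksquare$

\section{Proof of Theorems \ref{thm:gap} and \ref{thm:vortex}}\label{sec:vortex}

We set $\alpha=\frac12\min(\eps_0,\Mc)$, and we note that $M_\ell\geq\Mc$. We shall use the estimate
\begin{equation}\label{eq:vanish}
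D[w]\leq C\,M[w]^{2/3}\,\big(M[w]+K[w]\big)\Big(\sup_{y\in\R^3}\int_{B(y,1)}|w|^2\Big)^{1/3}.
\end{equation}
It combines $D[w]\leq C\|w\|^{4/3}\|w\|_{L^{8/3}}^{8/3}$ with the subcritical estimate for $\|w\|_{L^{8/3}}$ in \cite[Appendix B]{LeLe}.

\subsection*{Step 1 (Concentration at the Origin)}

\begin{lemma}\label{lem:cc}
Let $w_n\in X_\ell^+$ satisfy
\begin{equation}\label{eq:seq}
K[w_n]=1,\qquad\liminf_{n\to\infty}D[w_n]\geq2,\qquad\limsup_{n\to\infty}M[w_n]<2M_\ell .
\end{equation}
Then a subsequence converges weakly in $H^{1/2}$ to some $w$ with $M[w]\geq M_\ell$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. We first show that every sequence in $X_\ell$ satisfying \eqref{eq:seq} has, after translations along the $x_3$-axis, a weak limit of mass at least $M_\ell$.

By \eqref{eq:vanish}, there is $c>0$, depending only on $\ell$, such that for large $n$ some unit ball carries mass at least $c$ for $w_n$. The density $|w_n|^2$ is invariant under rotations about the axis and has bounded integral. These balls therefore stay at a bounded distance from the axis. After translating along the axis, we obtain $w_n\wto w\in X_\ell$, and $M[w]\geq c$ by Rellich's theorem. If $M[w]\geq M_\ell$, we are done.

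Otherwise $2K[w]-D[w]>0$, by the definition of $M_\ell$. Put $r_n=w_n-w\in X_\ell$. Each of the functionals $M$, $K$, $D$ takes at $w_n$ the sum of its values at $w$ and $r_n$, up to $o(1)$. For $D$ this follows from the Brezis--Lieb lemma \cite{BrLi} in $L^{12/5}$ and the Hardy--Littlewood--Sobolev inequality. Hence
$$\lim D[r_n]>2\lim K[r_n],\qquad\lim M[r_n]\leq\lim M[w_n]-c .$$
Since $D\leq CKM$, we also have $\lim K[r_n]>0$. After a mass-preserving dilation by convergent factors, $r_n$ again satisfies \eqref{eq:seq}.

We repeat the argument with $r_n$. The mass drops by $c$ each time, so after finitely many steps we find a weak limit of mass at least $M_\ell$. As $r_n\wto0$, a nonzero weak limit of translates of $r_n$ comes from translations that diverge. It is therefore also a weak limit of translates of $w_n$. This proves the first claim.

Now let $w_n$ be even in $x_3$. If the translations were unbounded, the limit and its mirror image would account for mass $2M_\ell$, contradicting \eqref{eq:seq}. So they are bounded and can be dropped.
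\end{proof}

\subsection*{Step 2 (No Concentration Elsewhere)}

\begin{lemma}\label{lem:small}
There is $\delta=\delta(\ell)\in(0,1/6]$ such that every $w\in X_\ell^+$ with $M[w]\leq M_\ell+\alpha$ and $D[w]\geq2K[w]$ satisfies
$$\int_{B(x,3\delta|x|)}|w|^2\leq\eps_0\qquad\text{for all }x\neq0 .$$
\end{lemma}

\begin{proof}
Suppose not. Then there are such functions $w_n$ and balls $B_n=B(x_n,3\delta_n|x_n|)$, with $\delta_n\to0$, for which $\int_{B_n}|w_n|^2>\eps_0$. The statement is invariant under dilations, so we may assume $K[w_n]=1$. By Lemma \ref{lem:cc}, a subsequence satisfies $w_n\wto w$ with $M[w]\geq M_\ell$. Hence $\limsup\|w_n-w\|^2\leq\alpha$.

Along a further subsequence, either the radii of $B_n$ tend to zero or the balls escape to infinity. In both cases $\int_{B_n}|w|^2\to0$. Thus $\limsup\int_{B_n}|w_n|^2\leq\alpha<\eps_0$, a contradiction.
\end{proof}

\subsection*{Step 3 (Proof of Theorem \ref{thm:vortex})}
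Let $u_0$ be as in the theorem. The energy is negative and $\omega\geq|p|$, so $D[u(t)]\geq2K[u(t)]$ for all $t$. Lemma \ref{lem:small} then gives \eqref{eq:small}. By Proposition \ref{prop:crit}, $T<\infty$, which is $(i)$.

The same proposition shows that $xu(t)$ is bounded in $H^{1/2}$. By Rellich's theorem and the bound on $\|xu(t)\|$, the family $u(t)$ is precompact in $L^2(\{|x|\geq R\})$ for every $R>0$. Since $u(t)\wto u_*$, we obtain $(ii)$.

For $(iii)$, take $t_n\to T^-$ and put
$$\sigma_n=K[u(t_n)]\to\infty,\qquad w_n(x)=\sigma_n^{-3/2}u(t_n,x/\sigma_n).$$
Lemma \ref{lem:cc} provides a weak limit $w$ with $M[w]\geq M_\ell$. For all $R,R'>0$, along the corresponding subsequence,
$$\mu(\{|x|\leq R\})\geq\limsup_{n\to\infty}\int_{|x|\leq R'/\sigma_n}|u(t_n)|^2=\int_{|x|\leq R'}|w|^2 .$$
Letting $R'\to\infty$ and $R\to0$ gives $M_*\geq M_\ell$. The upper bound holds because $\mu(\R^3)=M[u_0]$.

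It remains to construct data of a given mass $M\in(M_\ell,M_\ell+\alpha]$. By Lemma \ref{lem:Ml}$(i)$ and density, there is $w\in X_\ell^+\cap C_0^\infty$ with $2K[w]M[w]<M\,D[w]$. We multiply $w$ by a constant so that $M[w]=M$. Then $2K[w]<D[w]$. For $u_0(x)=\lambda^{3/2}w(\lambda x)$ we have
\begin{equation}\label{eq:scale}
E[u_0]\leq\tfrac\lambda4\big(2K[w]-D[w]\big)+\tfrac m2M,
\end{equation}
and this is less than $-mM$ for large $\lambda$. \hfill$\blacksquare$

\subsection*{Step 4 (Proof of Theorem \ref{thm:gap})}
By Lemma \ref{lem:Ml}, the sequence $M_\ell$ is nondecreasing and unbounded. For large $M$ there is thus an $\ell$ with $M_\ell<M\leq M_{\ell+1}$, and $\ell\to\infty$ as $M\to\infty$. The same lemma gives $M\leq M_{\ell+1}\leq\ell$ for large $M$, and
$$M-M_\ell\leq M_{\ell+1}-M_\ell\leq\frac{M_\ell}{\ell}\leq\frac{2\pi+o(1)}{\log\ell}.$$
For $M$ larger than a universal constant $M_0$, we therefore have $M-M_\ell\leq7/\log M\leq\alpha$. Theorem \ref{thm:vortex} now provides the solution. \hfill$\blacksquare$

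\section{Proof of Theorem \ref{thm:hartree}}\label{sec:hartree}

We call $\gamma$ \emph{admissible for $\kappa$} if it belongs to the set in the definition of $\Mr(\kappa)$. This set is invariant under dilations, and it is not empty. Indeed, let $\gamma$ be $\kappa$ times the projection onto the Dirichlet eigenfunctions of the unit ball with eigenvalue at most $\lambda$. Its rank $n$ is of order $\lambda^{3/2}$, and $K[\gamma]\leq\kappa n\sqrt\lambda$, while $D[\gamma]\geq\kappa^2n^2/2$. So $\gamma$ is admissible for large $\lambda$. By Kato's inequality, $D[\gamma]\leq\frac\pi2K[\gamma]\tr\gamma$, so every admissible $\gamma$ has $\tr\gamma\geq4/\pi$.

\subsection*{Step 1 (Compactness)}

\begin{lemma}\label{lem:rad}
Let $\gamma_n$ be radial operators with bounded traces such that
$$0\leq\gamma_n\leq\kappa_n,\qquad\kappa_n\to\kappa\in[0,\infty),\qquad K[\gamma_n]=1,\qquad\liminf_{n\to\infty}D[\gamma_n]\geq2 .$$
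Then $\kappa>0$. Along a subsequence, $\rho_{\gamma_n}\wto\rho_\gamma$ weakly in $L^{3/2}$ for some $\gamma$ that is admissible for $\kappa$.
\end{lemma}

\begin{proof}
Put $S=(1+|p|)^{1/2}$. The operators $S\gamma_nS$ are bounded in the trace class, so a subsequence converges weakly-$*$ to some $S\gamma S$. The operator $\gamma$ is radial, with $0\leq\gamma\leq\kappa$ and $K[\gamma]\leq1$.

By Sobolev's inequality, $\rho_{\gamma_n}$ is bounded in $L^{3/2}$. For bounded, compactly supported $f$, the operator $S^{-1}fS^{-1}$ is compact. Hence $\rho_{\gamma_n}\wto\rho_\gamma$.

On the ball $B(0,R)$, the kernel $|x-y|^{-1}$ defines a compact operator from $L^{3/2}$ to $L^3$. By Newton's theorem, the region $\max(|x|,|y|)\geq R$ contributes at most $(\tr\gamma_n)^2/R$ to $D[\gamma_n]$. It follows that
$$D[\gamma]=\lim D[\gamma_n]\geq2\geq2K[\gamma].$$
In particular $\gamma\neq0$, and so $\kappa>0$.
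\end{proof}

The limit satisfies $\tr\gamma\leq\liminf\tr\gamma_n$. Applying the lemma to minimizing sequences, we conclude that the infimum $\Mr(\kappa)$ is attained, that $\Mr$ is lower semicontinuous, and that $\Mr(\kappa)\to\infty$ as $\kappa\to0$.

Now let $\gamma(t)$ be a radial finite-rank solution that blows up at $T<\infty$. We take $t_n\to T^-$ and dilate $\gamma(t_n)$ so that its kinetic energy $K$ equals $1$. By conservation of energy, $D\to2$ along the dilated sequence. Since $\|\gamma(t)\|$ is conserved, Lemma \ref{lem:rad} applies. As in Step 3 of Section \ref{sec:vortex}, we obtain
\begin{equation}\label{eq:atom}
\mu(\{0\})\geq\Mr(\kappa)\qquad\text{whenever }\gamma_0\leq\kappa .
\end{equation}

\subsection*{Step 2 (Binding and Continuity)}

\begin{lemma}\label{lem:bind}
For all $\kappa,\eta>0$, there is a radial operator $\gamma'\geq0$ of finite rank, with range in $C_0^\infty$, such that
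$$\|\gamma'\|<\kappa,\qquad2K[\gamma']<D[\gamma'],\qquad\tr\gamma'<\Mr(\kappa)+\eta .$$
\end{lemma}

\begin{proof}
Let $\gamma$ attain $\Mr(\kappa)$, and put $V=|x|^{-1}*\rho_\gamma$. Since $\tr\gamma\geq4/\pi$, Newton's theorem gives $V\geq1/|x|$ for large $|x|$. The constant $\pi/2>1$ in Kato's inequality is sharp, also among radial functions \cite{He}. So there is a radial $\phi\in C_0^\infty(\R^3\setminus\{0\})$ with $K[\phi]<\int|\phi|^2/|x|$.

Both sides of this inequality are invariant under $\phi\mapsto\lambda^{-1}\phi(\cdot/\lambda)$. Dilates with widely separated $\lambda$ have disjoint supports and are almost orthogonal in $\dot H^{1/2}$. Hence the form of $|p|-V$ is negative definite on spaces of radial functions of arbitrarily large dimension.

We can therefore choose a normalized radial $\varphi$ with $\langle\varphi,(|p|-V)\varphi\rangle<0$ that is orthogonal to the finitely many eigenfunctions of $\gamma$ with eigenvalue above $\kappa/2$. For $0<s<\min(\kappa/2,\eta)$, the operator $\gamma_s=\gamma+s|\varphi\rangle\langle\varphi|$ satisfies $0\leq\gamma_s\leq\kappa$ and
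$$2K[\gamma_s]-D[\gamma_s]\leq2s\,\langle\varphi,(|p|-V)\varphi\rangle<0 .$$

We now modify $\gamma_s$ in three ways. We multiply it by a number slightly less than $1$. We keep only finitely many of its eigenspaces. Finally we replace the resulting operator $\tilde\gamma$ by $J\tilde\gamma J^*$, where $J=\chi(|x|/R)\chi(|p|/R)$, with $\chi$ as in Section \ref{sec:crit} and $R$ large. These operations preserve radial symmetry and increase neither the norm nor the trace. They change $K$ and $D$ as little as we wish.
\end{proof}

The operator $\gamma'$ is admissible for all $\kappa'$ near $\kappa$, so $\Mr$ is also upper semicontinuous. Thus $\Mr$ is continuous and nonincreasing, and it tends to $\infty$ at $0$. It therefore maps $(0,\kappa]$ onto $[\Mr(\kappa),\infty)$.

\subsection*{Step 3 (Conclusion)}
By \eqref{eq:atom}, we have $\mathfrak M_\kappa\subset[\Mr(\kappa),\infty)$. Conversely, let $M\geq\Mr(\kappa)$ and $\eta>0$. Choose $\kappa'\leq\kappa$ with $\Mr(\kappa')=M$, and take $\gamma'$ from Lemma \ref{lem:bind} for $\kappa'$ and $\eta$. As in \eqref{eq:scale}, a suitable dilate $\gamma_0$ of $\gamma'$ has energy less than $-m\tr\gamma_0$.

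The density of the solution is radial, so its mass in $B(x,3\delta|x|)$ is at most $C\delta^2\tr\gamma_0$. Hence \eqref{eq:small} holds for small $\delta$, and the solution blows up by Proposition \ref{prop:crit}. (Blowup for radial Hartree data goes back to \cite{FrLe2}.) Applying \eqref{eq:atom} with $\kappa'$, we get
$$M\leq\mu(\{0\})\leq\tr\gamma_0\leq M+\eta .$$
This proves Theorem \ref{thm:hartree}. \hfill$\blacksquare$

\appendix

\section{The Critical Mass of Vortices}\label{app:Ml}

\begin{lemma}\label{lem:Ml}
The numbers $M_\ell$, $\ell\geq1$, have the following properties.
\begin{enumerate}
\item[$(i)$] The infimum defining $M_\ell$ is unchanged if $X_\ell$ is replaced by $X_\ell^+$.
\item[$(ii)$] $M_\ell\leq M_{\ell+1}\leq(1+1/\ell)M_\ell$.
\item[$(iii)$] $M_\ell\to\infty$ as $\ell\to\infty$.
\item[$(iv)$] $M_\ell\leq(2\pi+o(1))\,\ell/\log\ell$ as $\ell\to\infty$.
\end{enumerate}
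\end{lemma}

\begin{proof}
In cylindrical coordinates $(s,\theta,x_3)$, an element of $X_\ell$ has the form $u=f(s,x_3)e^{i\ell\theta}$. The functionals $M[u]$ and $D[u]$ depend only on $|f|$. Moreover,
$$K[u]=\langle f,h_\ell^{1/2}f\rangle,\qquad h_\ell=-\partial_s^2-\frac1s\partial_s-\partial_{x_3}^2+\frac{\ell^2}{s^2},$$
in the space $L^2(2\pi s\,ds\,dx_3)$.

$(i)$ For a universal constant $c>0$, we have
$$K[u]=c\int_0^\infty\tau^{-3/2}\big(\|f\|^2-\langle f,e^{-\tau h_\ell}f\rangle\big)\,d\tau .$$
The kernel of $e^{-\tau h_\ell}$ is a Gaussian in $x_3-x_3'$ times a positive function of $(s,s')$. The Coulomb kernel is also symmetric decreasing in $x_3-x_3'$. For each $s$, replace $f(s,\cdot)$ by the symmetric decreasing rearrangement of its modulus. By Riesz's rearrangement inequality \cite[Chapter 3]{LiLo}, this does not increase $K$ and does not decrease $D$. It preserves $M$.

$(ii)$ We have $h_\ell\leq h_{\ell+1}\leq(1+1/\ell)^2h_\ell$, and the square root is operator monotone.

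$(iii)$ We normalize $u\in X_\ell$ so that $K[u]=M[u]=1$. From $h_\ell\geq\ell^2/s^2$ we get $\int|u|^2/s\leq1/\ell$. So a unit ball centered at distance $d$ from the axis carries mass at most $(d+1)/\ell$. By rotation invariance, it also carries mass at most $C/(d+1)$. Its mass is thus at most $C\ell^{-1/2}$, and \eqref{eq:vanish} gives $M_\ell\geq c\,\ell^{1/6}$.

$(iv)$ Fix a nonzero smooth function $\phi$ supported in the unit disc of $\R^2$. We take
$$f(s,x_3)=\phi\Big(\frac{s-1}{b},\frac{x_3}{b}\Big),\qquad b=\frac{\log\ell}{\ell}.$$
Then $K[u]\leq\|u\|\,\|\nabla u\|\leq(1+o(1))\,\ell\,M[u]$. Two points of the support whose angles differ by $\vartheta\in[-\pi,\pi]$ are at distance at most $2b+(1+b)|\vartheta|$. Hence
$$D[u]\geq\frac{M[u]^2}{2\pi}\int_{-\pi}^{\pi}\frac{d\vartheta}{2b+(1+b)|\vartheta|}=(1+o(1))\,\frac{\log\ell}{\pi}\,M[u]^2 ,$$
and $(iv)$ follows.
\end{proof}

\section{Localized Hardy Inequalities}\label{app:hardy}

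\begin{lemma}\label{lem:hardy}
Let $0<\delta\leq1/6$. Let $\rho\geq0$ satisfy $\int_{B(x,3\delta|x|)}\rho\leq\eps_0$ for all $x\neq0$, and define $V_1$ by \eqref{eq:V1}. Then \eqref{eq:H1} and \eqref{eq:H2} hold with a universal constant $C$.
\end{lemma}

\begin{proof}
For a ball $\mathcal B$ with center $y$ and radius $r$, we have
\begin{align}
\int_{\mathcal B}\frac{|f(x)|^2}{|x-y|}\,dx&\leq C\iint_{\mathcal B\times\mathcal B}\frac{|f(x)-f(x')|^2}{|x-x'|^4}\,dx\,dx'+\frac Cr\int_{\mathcal B}|f|^2,\label{eq:b1}\\
\int_{\mathcal B}\frac{|f(x)|^2}{|x-y|^2}\,dx&\leq C\int_{\mathcal B}|\nabla f|^2+\frac C{r^2}\int_{\mathcal B}|f|^2 .\label{eq:b2}
\end{align}
For $r=1$, these follow from the inequalities of Kato and Hardy after extending $f$ to $\R^3$. The general case follows by scaling.

Put $\mathcal B_y=B(y,2\delta|y|)$. If $|x-y|\leq\delta|x|$, then $x\in\mathcal B_y$. If $x\in\mathcal B_y$, then $y\in B(x,3\delta|x|)$ and $|y|\geq|x|/2$. In particular,
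\begin{equation}\label{eq:fubini}
\int_{\{y\,:\,x\in\mathcal B_y\}}\rho(y)\,dy\leq\eps_0\qquad\text{for all }x\neq0 .
\end{equation}
By the definition of $V_1$,
$$\int V_1|f|^2\leq\int\rho(y)\int_{\mathcal B_y}\frac{|f(x)|^2}{|x-y|}\,dx\,dy .$$
We insert \eqref{eq:b1} and integrate first in $y$, using \eqref{eq:fubini}. The double integral over $\R^3\times\R^3$ that results is a constant multiple of $K[f]$, so we obtain \eqref{eq:H1}.

Similarly, the Cauchy--Schwarz inequality gives
$$\int V_1^2|f|^2\leq\eps_0\int\rho(y)\int_{\mathcal B_y}\frac{|f(x)|^2}{|x-y|^2}\,dx\,dy ,$$
and \eqref{eq:H2} follows from \eqref{eq:b2} and \eqref{eq:fubini}.
\end{proof}

\end{document}
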